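\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}

\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tight}{Tight}

\begin{document}

\title[On the space of tight contact structures]{Finiteness of the space of
tight contact structures on a hyperbolic $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the space of tight contact structures on a closed hyperbolic
$3$-manifold has the weak homotopy type of a CW complex with finitely many
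cells in each dimension. In particular, the contact mapping class group of
each of these structures is finitely presented.
\end{abstract}

\maketitle

\section{Introduction}
On a closed, connected, oriented $3$-manifold $M$, the tight contact
structures fill a union of components $\Tight(M)$ of the space $\Xi(M)$ of
positive, cooriented contact structures. Colin, Giroux and Honda~\cite{cgh09}
proved that there are only finitely many such components if $M$ is atoroidal.
The topology of the components themselves has been studied for special
manifolds. Geiges and Klukas~\cite{gekl14}, completing work
in~\cite{gego04,bour06}, found that the fundamental group at the standard
structure on $T^3$ is~$\Z$; for related results see~\cite{dige10,gima17}.
The theorem of Eliashberg and Mishachev~\cite{elmi21} on the $3$-ball has since
led to the full homotopy type for $S^1\times S^2$, standard handlebodies and
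Legendrian fibrations with boundary~\cite{fmp,femi}, and to a gluing theorem
for connected sums~\cite{femu}. These results depend on cutting surfaces
that are particularly well adapted to the contact structure.

Here we extend the finiteness theorem of~\cite{cgh09}, for hyperbolic
manifolds, from the set of components to the whole homotopy type. A space is
of \emph{finite type} if it is weakly equivalent to a CW complex with finitely
many cells in each dimension.

\begin{thm}
\label{thm:main}
If $M$ is a closed, oriented hyperbolic $3$-manifold, then $\Tight(M)$ is of
finite type.
\end{thm}

No assumption is made about fillability, universal tightness, or the existence
of incompressible surfaces. On $T^3$ the statement fails already for~$\pi_0$.

\begin{cor}
\label{cor:cont}
Let $\xi$ be a tight contact structure on such a manifold.
Then $B\Cont(M,\xi)$ is of finite type. The groups $\pi_1(\Xi(M),\xi)$ and
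$\pi_0\Cont(M,\xi)$ are finitely presented.
\end{cor}

Indeed, Gray stability identifies $B\Cont(M,\xi)$ with the homotopy quotient of
a union of components of $\Tight(M)$ by $\Diff^+(M)$, and this group is homotopy
equivalent to a finite group by Gabai's theorem~\cite{gaba01}. The corollary is
a contact counterpart to the finiteness of $B\Diff$ conjectured by Kontsevich,
cf.~\cite{hamc97}. We know of no published proof, for a general hyperbolic
manifold, that either group is even finitely generated.

In Section~\ref{section:length} we filter the space of tight structures by the
twisting needed to make a fixed spine of $M$ Legendrian. Bounded twisting is
controlled by~\cite{elmi21}. The problem is to reduce large twisting
continuously in families. As in~\cite{cgh09}, a spine that cannot be shortened
in an obvious way determines a normal lamination, and compressible normal tori
cause the main difficulty. We deal with them by including a closed geodesic in
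the spine and giving its twisting priority over that of the other edges.
Sections \ref{section:cores} and~\ref{section:normal} supply the contact
geometric and the topological ingredients, respectively.

\section{A filtration by length}
\label{section:length}
We use convex surface theory, including Giroux flexibility, Legendrian
realisation and edge-rounding, as presented in~\cite{giro91,hond00,geig08}.
Recall that the foliations divided by a given multicurve form a contractible
space. So do the tight contact structures on a ball with a given convex
boundary whose dividing set is connected~\cite{elmi21}, see also~\cite{fmp}.

Call a contact structure on $D^2\times J$, with $J$ an interval,
\emph{standard} if it equals
\[ \ker(\cos\theta(z)\,dx-\sin\theta(z)\,dy),\qquad \theta'>0.\]
Vertical lines are then Legendrian. Vertical planes, which we call \emph{flat},
are convex with horizontal dividing curves, spaced $\pi$ apart in~$\theta$.
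Round vertical cylinders are convex and divided by two helices.

A \emph{tube} $T$ in a tight contact manifold is an embedded $D^2\times[0,1]$
that is standard near its ends, with $\theta\in2\pi\Z$ at the ends. A
\emph{core} is an unknotted arc in $T$ that joins the ends, is vertical near
them, and misses the lateral boundary. It inherits the product framing. The
\emph{length} of a framed Legendrian arc is minus its twisting number. Write
$\ell(T)$ for the least length of a Legendrian core joining the centres of
the ends. We shall use the following properties.
\begin{itemize}
\item[(T1)] Enlarging $T$ does not increase $\ell(T)$, and $\ell(T)\leq n$ is an
open condition on the contact structure.
\item[(T2)] If the lateral boundary is convex, tightness forces its dividing set
to consist of two arcs from end to end. They wind $\ell(T)$ times around~$T$,
by the uniqueness theorem for the ball and the Bennequin
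inequality~\cite{elia92}. Since convex annuli are dense, $\ell$ is locally
bounded below, and it is additive when $T$ is cut along a standard
cross-section.
\item[(T3)] In a standard piece where $\theta$ makes a full turn, a core can
pass from one vertical line to another without change of length, along the
horizontal segment at a height where that segment is Legendrian.
\end{itemize}

From now on $M$ is hyperbolic. Fix a simple closed geodesic $K$, for instance a
shortest one. Its exterior $E$ is hyperbolic~\cite{koji88,saka91}, and hence
decomposes into convex ideal polyhedra~\cite{eppe88}. Choose a ball $B$ about a
point of $K$ and thicken the rest of $K$ to a tube~$T_K$. Slide the ends of the
ideal edges along $\partial E$ onto $\partial B$, and thicken these edges to
tubes as well. After an isotopy, the boundary of each face consists of arcs on
$\partial B$ and vertical lines on the tubes. Add further edges that subdivide
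the faces into triangles and bigons, such that each edge, including~$K$, bounds
a bigon together with another edge. We have now a spine with a single vertex
$B$ and tubes~$T_e$. The faces cut its complement into balls, the \emph{cells}.
A cell meets the tubes in vertical \emph{strips}.

Fix a contact structure near $B$ that makes $B$ a Darboux ball with convex
boundary, the edges Legendrian rays from its centre, and the tubes standard near
their ends. Let $X$ be the space of tight contact structures on $M$ with this
germ. Up to homotopy, $X$ is the fibre of the evaluation map
$\Tight(M)\rightarrow S^2$ at a point. So it suffices to show that $X$ is of
finite type. Put $\ell_e=\ell(T_e)$ and
\[ X_n=\{\xi\in X\colon \ell_e(\xi)\leq n\text{ for all }e\}.\]
If $e$ and $e'$ bound a bigon, the Bennequin inequality gives a uniform lower
bound on $\ell_e+\ell_{e'}$. Thus each $\ell_e$ is also bounded below on~$X_n$.
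By isotopy extension, moving the tubes, or moving $B$ through contact
embeddings, amounts to a deformation in~$X$. We use this without comment.

Local choices will be assembled by \emph{colouring}. This is a version of the
use of parallel surfaces in~\cite{hatc76}; for related arguments with convex
surfaces see~\cite{fmp}. Let $\xi_p$ be a family parametrised by a locally
finite polyhedron of dimension~$k$. There are arbitrarily fine, locally finite
covers by compact sets $C_\alpha$ with compact neighbourhoods $C_\alpha^+$,
coloured by $0,\ldots,k$, such that the $C_\alpha^+$ of any one colour are
disjoint. Reserve disjoint open subsets of $M$ for the colours. Suppose that for
each $p$ and each colour we have an isotopy, supported in the reserved set,
that puts $\xi_p$ into some preferred position. For a fine enough cover, Gray
stability allows us to make the family constant over $C_\alpha^+$ on the relevant
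compact part of the reserved set. This requires no change where the family is
constant already. Now perform the isotopy over $C_\alpha$ and damp it out
in~$C_\alpha^+$. These operations do not interfere with one another, and
afterwards each $\xi_p$ is in the preferred position for at least one colour.

\begin{lem}
\label{lem:wall}
Let $Y$ be weakly equivalent to a locally finite polyhedron. Suppose that for
each $k$ there is a subspace $Y_k$ of finite type into which every map from a
locally finite $k$-dimensional polyhedron to $Y$ can be deformed. Then $Y$ is of
finite type.
\end{lem}

\begin{proof}
The $(k-1)$st Postnikov section of $Y$ is a retract of that of $Y_k$, and the
latter has a model with finite $k$-skeleton. By Wall's
criterion~\cite[Theorem~A]{wall65}, so does the former. Hence $Y$ has a model
with finite $(k-1)$-skeleton for every~$k$, and by the same theorem it is of
finite type.
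\end{proof}

The first hypothesis holds for our spaces of contact structures, which are
weakly equivalent to open subsets of separable Fr\'echet spaces.

\begin{prop}
\label{prop:bounded}
For all $k$ and $n$ there is a subspace of $X$ of finite type into which every
$k$-dimensional family in $X_n$ can be deformed.
\end{prop}

\begin{proof}
We first show that the space of tight structures on a handlebody with a given
convex boundary is of finite type. Choose $k+1$ parallel copies of a complete
system of meridian discs, with Legendrian boundaries that meet the dividing set.
Let $Y^i$ be the open set of structures for which the $i$th copy is convex.
Colouring deforms any $k$-dimensional family into $\bigcup Y^i$. In an
intersection of some of the $Y^i$, the discs in question have dividing sets
without closed components, so there are finitely many possibilities up to
isotopy. For each of them the characteristic foliations form a contractible
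space. The structures with given foliations form a space that is empty or
contractible, since the discs cut the handlebody into balls. So $\bigcup Y^i$ is
of finite type, and Lemma~\ref{lem:wall} applies.

Now take a $k$-dimensional family in $X_n$. After a radial isotopy, the
concentric subtubes of half the radius have length at most~$n$. Fix $k+1$ radii
larger than this. Let $X^i\subset X$ be the open set where the cylinders of the
$i$th radius are convex in all tubes and bound subtubes of length at most~$n$.
Colouring deforms the family into $\bigcup X^i$. On an intersection of some of
the $X^i$, only finitely many dividing sets occur on the cylinders in question,
by (T2) and the lower bound on lengths. These cylinders cut $M\setminus B$ into
handlebodies. For given characteristic foliations, the tight structures thus
form a union of components of a product of spaces of finite type. It follows as
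before that $\bigcup X^i$ is of finite type.
\end{proof}

\section{Parallel cores and holonomy}
\label{section:cores}
Each colour will need its own copy of an edge. Parallel copies of a core on a
convex cylinder have length $|\ell|$ rather than~$\ell$, so we have to find
cylinders with $\ell\geq0$ and yet not too large. Let $T(r)\subset T$ be the
concentric subtube of radius~$r<1$. In this section $\xi_p$, $p\in I^k$, is a
family of tight structures near $T$, standard and independent of $p$ near the
ends of~$T$. Put $c=2(k+1)^3$.

\begin{lem}
\label{lem:jumps}
Let $0<r_0<r_1<1$. After an arbitrarily small isotopy in $T$, none of the
non-increasing functions $r\mapsto\ell(T(r),\xi_p)$ jumps by more than $c$ at a
point of $[r_0,r_1]$.
\end{lem}

\begin{proof}
The lateral boundaries form a $(k+1)$-parameter family of annuli~$S$. Near the
ends we alter them, invariantly under the radial contact vector field, so that
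each boundary circle is Legendrian and consists of two leaves running from a
source to a sink. All perturbations below are pushes in the normal direction,
away from the boundary.

By jet transversality we may assume that the zeros of all characteristic
foliations have finite multiplicity. The divergence at a zero does not vanish.
So a negative zero has at most two outgoing leaves, and a positive zero at most
two incoming ones. Call these leaves separatrices. A leaf from a negative to a
positive zero is \emph{retrograde}.

A separatrix leaving a negative zero lies on a local centre-unstable curve. This
curve can be chosen to depend in a $C^1$ manner on parameters, and it contains
all leaves of nearby foliations that remain close to the zero in negative time.
The analogous statement holds at positive zeros. Therefore the persistence of
$q$ given retrograde leaves implies $q$ equations of class~$C^1$. Pushing $S$ at
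one point of each leaf varies these equations independently. Countably many such
local systems account for all annuli with $q$ retrograde leaves. As in the
Kupka--Smale theorem, it follows that in a generic family each $S$ has
$q\leq k+1$ retrograde leaves.

Fix such an $S$, of radius~$r$. Every regular point has a flow box that no leaf
crosses twice, on $S$ or on any sufficiently close annulus. Otherwise a further
small push would produce a closed leaf, contradicting tightness. In particular,
each half-leaf converges to a zero. Choose disjoint boxes of this kind, one on
each retrograde leaf, that meet no other separatrix. Let $S_0$ and $S_1$ be
obtained by pushing $S$ slightly inwards and outwards, respectively, in these
boxes. For generic amplitudes they have no retrograde leaves: such a leaf would
have to leave the last box it visits along the original retrograde leaf, and
when the other amplitudes are given, at most one amplitude in that box achieves
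this. So $S_0$ and $S_1$ are convex by Giroux's criterion~\cite{giro91}. They can
be pushed off $S$ to the inside and the outside. By (T1) and (T2), the jump at
$r$ is at most the difference between the winding numbers of their dividing
sets.

The positive region of $S_1$ retracts to the graph of positive zeros and their
incoming separatrices. This graph contains an arc $\gamma_+$ joining the two
boundary sources. Likewise, the negative graph of $S_0$ contains an arc
$\gamma_-$ joining the two boundary sinks. The difference of the winding numbers
is, up to sign, the intersection number $\gamma_+\cdot\gamma_-$. Outside the boxes
the two foliations agree, so the arcs can meet there only along common segments
between boxes. Only $q$ separatrices of either graph enter a box at all, and each
of them crosses each box at most once. There are thus at most $q^3$ pairs of
passages through a common box, and at most $q^3$ common segments. Each
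contributes at most one to $|\gamma_+\cdot\gamma_-|$.
\end{proof}

\begin{prop}
\label{prop:sectors}
Divide $D^2$ into finitely many sectors. Let finitely many compact sets
$C_j\subset I^k$ and integers $n_j\geq c$ be given, with
$\ell(T,\xi_p)\leq n_j$ on~$C_j$. After an isotopy supported in the interior of
$T$, each sector contains, for $p\in C_j$, a Legendrian core of length at
most~$n_j$.
\end{prop}

\begin{proof}
In the standard part near one end, move a thin subtube into a neighbourhood of a
highly stabilised copy of the axis. By (T2) we then have $\ell(T(r_0))>c$ for some
small $r_0$ and all~$p$. Choose $r_1$ with $\ell(T(r_1))\leq n_j$ on each~$C_j$, and
apply Lemma~\ref{lem:jumps} on a slightly larger range of radii. Each $p\in C_j$
then has an interval of radii on which $\ell$ takes a constant value
in~$[0,n_j]$. Convex annuli near the ends of this interval persist, so a smaller
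interval serves for all nearby parameters.

Cover the $C_j$ by finitely many such neighbourhoods, and shrink the intervals
until they are disjoint. For each neighbourhood apply colouring, with $k+1$
disjoint subintervals as reserved sets. In the preferred position, a cylinder is
convex, and one vertical line in each sector is Legendrian and meets the dividing
set minimally. The winding number being non-negative, it equals the length of
these lines.
\end{proof}

The other tool is a way of shortening an arc. Let $P$ be a ball in a tight
contact manifold. Suppose that $\partial P$ contains a convex annulus $A$ with a
spanning Legendrian arc $a$ transverse to the dividing set. Suppose that a
dividing curve leaves $a$, runs once around $A$, and returns to $a$ a distance of
$2|h|$ intersection points away. We give the \emph{holonomy} $h$ the positive sign
if the curve winds in the same sense as the helices on the boundary of a standard
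tube. Tightness excludes $h=0$.

\begin{lem}
\label{lem:hol}
The segment of $a$ between the ends of this curve can be replaced by a Legendrian
arc, isotopic to it in $P$, that is shorter by $|h-1|$. The gains from curves with
disjoint segments add up.
\end{lem}

\begin{proof}
Follow the dividing curve instead of $a$, and apply Legendrian realisation. With
respect to the framing given by $A$, this saves~$|h|$. The new arc is a helix with
one turn. When it is straightened in $P$, its framing differs from that of $a$ by
one full twist, whose sign depends only on the sense of winding. In a standard
tube we have $h=1$ and the two arcs have the same length. So the gain is
$|h|-\operatorname{sign}h$. Several turns can be straightened one after the other.
\end{proof}

Our annuli will consist of convex pieces joined by pieces of round cylinders in
standard regions, where they are flat and radial. Run around $A$ anticlockwise,
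as seen from above, and measure heights by~$\theta$. When a dividing curve passes
around a cylinder through a sector of angle $\beta$ lying in $P$, it rises
by~$\beta-\pi$. Indeed, it rises by $\beta$ along the helix and by a constant due
to edge-rounding, and the total vanishes for $\beta=\pi$. Writing $\delta$ for the
rises along the other pieces, we obtain
\begin{equation}
\label{eqn:hol}
2\pi h=\sum(\pi-\beta)-\sum\delta.
\end{equation}

\section{Normal laminations}
\label{section:normal}
Let $\bw=(w_e)$ be a vector of non-negative weights with sum~$1$. Give the edge $e$
a uniform measure of mass~$w_e$. Suppose the weights satisfy the triangle
inequalities on each face, where a bigon counts as a triangle with a side of
weight zero. Then there is a unique way to join the sides of each face by
measure-preserving bands of parallel arcs.

On the boundary of a cell these arcs continue across the strips. Follow one of
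them until it first meets some strip for the second time, and consider the
segment between the two meetings. If a band of positive width consists of such
segments with distinct ends, we call it a \emph{return band}. If there is no
return band, almost all curves close up and meet each strip at most once. They
fall into finitely many parallel families $P$ of widths~$w_P$. Spanning them by
discs gives a \emph{normal} measured lamination $\LL$, with Euler characteristic
\[ \chi=\sum_P w_P-\sum_a w_a+\sum_e w_e,\]
where the $w_a$ are the widths of the bands in the faces. Integral weights on the
same discs that satisfy the matching equations define normal surfaces.

\begin{lem}
\label{lem:angle}
A normal lamination or surface disjoint from $K$ has $\chi\leq0$. If equality
holds, its leaves are tori parallel to~$\partial E$.
\end{lem}

\begin{proof}
This is Casson's argument, cf.~\cite{lack00}. The boundary of each disc lies on an
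ideal polyhedron and crosses some of its edges, each at most once. The sum $s_P$
of the exterior dihedral angles at these edges is at least $2\pi$, with equality
only for the link of an ideal vertex~\cite{rivi96}. The interior angles around an
edge add up to $2\pi$, so $2\pi\chi=\sum w_P(2\pi-s_P)$.
\end{proof}

A \emph{bigon} for a surface or leaf $F$ transverse to $K$ is an embedded disc $D$
bounded by an arc $D\cap K$, its base, and an arc $\alpha\subset F$ along which
$D$ is transverse to~$F$. The interior of $D$ may meet~$F$.

\begin{lem}
\label{lem:geodesic}
Let $F\subset M$ be a sphere or torus that is transverse to $K$ and meets it. If
$F\cap E$ is incompressible in $E$, it is a boundary parallel annulus. In any
case, $F$ has a bigon.
\end{lem}

\begin{proof}
Suppose $F\cap E$ is incompressible but not such an annulus. As $\partial E$ is a
torus, $F\cap E$ is then boundary incompressible, and by the loop theorem no arc
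in it between distinct boundary circles is homotopic into~$\partial E$. The image
of $\pi_1F$ in $\pi_1M$ is cyclic, so $F$ lifts to a cover $\mathbb H^3/\Z$. The
distance to the core geodesic of this cover is proper and has a single minimum
on each lift of $K$, unless that lift is the core itself. So in a large solid
torus containing $F$, these other lifts form a trivial tangle, with disjoint
bridge discs that miss the core if it is a lift of~$K$. Incompressibility allows
us to remove circles of intersection between $F$ and the bridge discs. An
outermost arc of intersection would be homotopic into~$\partial E$. Thus $F$ misses
the discs and meets only the core. But then $F\cap E$ lifts to an incompressible
surface in $T^2\times I$ with boundary on one side, and again contains an arc of
the forbidden kind.

In general, compress $F\cap E$ as far as possible. Some resulting component meets
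$K$ and has a bigon by what we have just shown. Its arc $\alpha$ can be isotoped
off the compressing discs into~$F$.
\end{proof}

\begin{lem}
\label{lem:bigon}
If $w_K>0$ and $\chi\geq0$, then a leaf of $\LL$ has a bigon $D$ that extends
across $\alpha$ by a band of positive width of parallel arcs in leaves, with ends
on~$K$.
\end{lem}

\begin{proof}
A measured lamination is a finite disjoint union of families of parallel compact
leaves and of exceptional minimal sets~\cite{mosh88}. By Lemma~\ref{lem:angle}, one
of these meets $K$ and has $\chi\geq0$. We discard the others. For a family of
compact leaves, Lemma~\ref{lem:geodesic} gives the result. So let $\LL$ be
exceptional and minimal. By minimality, every sufficiently large connected union
of its normal discs meets~$K$. Suppose there is no bigon as required.

Take a fibred neighbourhood $V$ of $\LL$ with horizontal boundary
$\partial_hV\subset\LL$, such that $K\cap V$ consists of fibres. The completed
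components of $V\setminus\LL$ are $I$-bundles. Remove the compact ones from~$V$.
Then add to $V$ all complementary components that are products $D^2\times I$
disjoint from~$K$. Each $I$-bundle is now non-compact, and hence has a fibre
lying on~$K$. Let $G$ be the closure of $M\setminus V$. We make three observations.

(a) There is no bigon in $G$ with $\alpha\subset\partial_hV$, since leaves
accumulate on the other side of~$\alpha$.

(b) There is no monogon in $G\setminus K$, that is, no disc bounded by a fibre of
the vertical boundary $\partial_vV$ and an arc in~$\partial_hV$. For a monogon
could be extended through the adjacent $I$-bundle to a fibre on $K$, giving a
bigon as required.

(c) The surface $\partial_hV\setminus K$ is incompressible in $G\setminus K$.
Suppose that $\gamma$ bounds a compressing disc. Since the $I$-bundles are
non-compact, $\gamma$ bounds no disc disjoint from $K$ in its leaf. The nearby
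leaves contain parallel copies of $\gamma$; compress those in a layer of small
measure~$\varepsilon$. The result is a measured lamination with $\chi>0$. It
contains a family of spheres of positive measure: in approximating surfaces the
number of spheres is proportional to the total weight, so a definite proportion
have bounded size, and these persist in the limit. If one of these spheres meets
$K$, Lemma~\ref{lem:geodesic} provides a bigon, whose arc can be moved off the
compressing discs. So they miss $K$, and their size is therefore bounded
independently of~$\varepsilon$. For small $\varepsilon$, a path of bounded size
in a leaf cannot join two different curves of the layer, because the holonomy
is isometric. Hence each sphere comes from a disc of bounded size spanning one
copy of~$\gamma$. As $\varepsilon\to0$ these discs give a disc spanning $\gamma$
and disjoint from $K$, a contradiction.

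Join each annulus of $\partial_vV$ to a fibre on $K$ by a path in its $I$-bundle.
Since $\chi$ is a rational linear function of the weights, we can approximate
$\LL$ by a weighted two-sided normal surface $F\subset V$ with $\chi(F)\geq0$ that
contains $\partial_hV$ and runs alongside these paths. Then every $I$-bundle of
$V\setminus F$ adjacent to $\partial_vV$ has a fibre on~$K$. By
Lemma~\ref{lem:angle}, a sphere or torus component of $F$ meets~$K$. By
Lemma~\ref{lem:geodesic} and an innermost argument, there is a disc $\Delta$ with
interior disjoint from $F$ that is a compressing disc for $F\setminus K$ or a
bigon. We conclude as Floyd and Oertel~\cite{floe84} do, choosing $\Delta$ to meet
$\partial_vV$ minimally.

An innermost circle of intersection would be a core of a vertical annulus. It
cannot bound a disc disjoint from $K$ in an $I$-bundle, as that has a fibre
on~$K$. If it bounded such a disc in $G$, then (c) and the irreducibility of $E$
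would give a product $D^2\times I$ in~$G$. So there are no circles. Arcs with both
ends on one boundary circle of an annulus can be removed by cutting~$\Delta$. If
arcs remain, an outermost piece of $\Delta$ not containing the base is a monogon.
It cannot lie in an $I$-bundle, nor in $G$ by~(b). So $\Delta$ misses
$\partial_vV$. An $I$-bundle contains neither compressing discs nor bigons, so
$\Delta\subset G$. This contradicts (a) or~(c).
\end{proof}

Altogether, each weight vector $\bw$ belongs to one of the following cases.
\begin{enumerate}
\item A triangle inequality fails, or there is a return band.
\item It defines a normal lamination with $\chi<0$.
\item It defines a normal lamination with $w_K>0$ and a bigon as in
Lemma~\ref{lem:bigon}.
\item It is the weight vector of the torus parallel to $\partial E$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}
The theorem rests on the following statement about families.

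\begin{prop}
\label{prop:shorten}
For all $k$ and $n$ there is an $n'$ such that every map
$(I^k,\partial I^k)\rightarrow(X,X_n)$ is homotopic, relative to the boundary, to a
map into~$X_{n'}$.
\end{prop}

By induction over the skeleta, this allows us to deform every $k$-dimensional
family in $X$ into some $X_n$ with $n$ depending only on~$k$.
Proposition~\ref{prop:bounded} and Lemma~\ref{lem:wall} then show that $X$ is of
finite type, which proves Theorem~\ref{thm:main}.

The alternative between boundary parallel dividing arcs and normal position that
we use below is due to Colin, Giroux and Honda~\cite{cgh09}. They choose a
Legendrian triangulation with extremal twisting, and they absorb compressible
tori into Dehn twists. These choices cannot be expected to vary continuously.
We use instead shortening moves that different colours can perform at the same
time.

Fix $k$, and let $m_0$ be a constant to be specified in Step~1 below. A
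\emph{bound} for a family $\xi_p$, $p\in I^k$, is a function $\bn=(n_e)$ on $I^k$ with
finitely many values, all of whose entries are integers $\geq m_0+c$, such that
$\ell_e(\xi_p)\leq v_e$ for all $p$ in the closure of $\bn^{-1}(\bv)$. Bounds exist by
(T1) and compactness. The \emph{energy} of a vector is $\En(\bv)=\sum W_ev_e$, for
positive integers $W_e$ to be chosen. We write $|\cdot|$ for the maximum norm.

\begin{lem}
\label{lem:step}
There are integers $W_e$, $b$, $N_0$ and finitely many weight vectors $\bw$, with
numbers $\eta=\eta(\bw)>0$, such that the sets
$\{|\bx-t\bw|<\eta t/2\}$, $t>0$, cover all non-zero $\bx\geq0$, and the following
holds. Let $\bn$ be a bound, let $N\geq N_0$, let $|\bn-N\bw|\leq\eta N$ on a set
$Z\subset I^k$, and let $U$ be a neighbourhood of~$\overline Z$. Then there are a
deformation of the family supported in $U$, a bound $\bn'$ for the new family that
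equals $\bn$ outside $U$, and a neighbourhood $U'\subset U$ of $\overline Z$ such that
each $p$ satisfies one of these conditions:
\begin{itemize}
\item[(i)] $\En(\bn'(p))\leq\max_Z\En(\bn)-\eta N/2$;
\item[(ii)] $n_e'(p)\leq n_e(p)+b$ for all $e$, and
$\En(\bn'(p))<\En(\bn(p))$ if $p\in U'$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:shorten}]
Cover the compact set $\{\bx\geq0\colon 1/2\leq\En(\bx)\leq1\}$ by finitely many of the
sets $\{|\bx-t\bw|<\eta t/2\}$, say $m$ of them. Put $b_1=b\sum W_e$ and $g=mb_1$. Choose a
bound whose energy near $\partial I^k$ is controlled in terms of $k$ and~$n$, and let
$L$ be its maximal energy. It suffices to lower $L$, whenever it exceeds a
constant depending only on $k$, by a deformation supported near the set of
parameters with energy at least~$L-g$.

Let $Z_j$ consist of those parameters $p$ in this set for which $\bn(p)/L$ lies in
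the $j$th member of the cover. For $j=1,\ldots,m$ in turn, apply
Lemma~\ref{lem:step} $g+1$ times, with $N=tL$. Before each application, delete from
$Z_j$ the parameters whose current energy is less than $L-g-1$. Take $U$ inside the
set $U'$ of the preceding application with the same~$j$.

The number of steps is independent of~$L$. A parameter that once falls under (i)
has its energy below $L$ by an amount proportional to $L$, and it stays below
$L-g-1$. For any other parameter the entries of the bound rise by a bounded amount
in total. So the bound of a parameter that remains in $Z_j$ has changed by a
bounded amount, and the lemma is applicable if $L$ is large. Because the supports
are nested, the energy of a parameter that always falls under (ii) rises at most
once for each $j$, and hence by at most $g$ in total. A parameter in $Z_j$ is either
lowered $g+1$ times, or it has energy less than $L-g-1$ at some point. In the end,
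all energies are less than~$L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We begin with an arbitrary~$\bw$. The choices are made in this order: a smooth
configuration depending on $\bw$ and $k$, then a small $\eta$, then the $W_e$ and an
integer $d\geq1$, and finally a large~$N_0$. The constants in $O(\eta N)$ depend only
on the configuration. Each modification is damped out in a neighbourhood of
$\overline Z$ on which the earlier ones have been completed.

\smallskip
\emph{Step 1. Making the tubes standard.}
Shrink $B$ by the contact dilation, and prolong the tubes along the Legendrian
rays. This increases no length. The family is now independent of $p$ on a larger
ball $B'\supset B$ and near the prolongations. We are free to choose the framing,
and hence the length, of a prolongation, at the expense of the rest of the tube.
So we can arrange the following picture.

Parametrise the part of each tube outside $B'$ by $[0,1]$. Away from its \emph{soft
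part} $[\eta/2,\eta]$, each tube, of radius $1$, lies in a standard \emph{collar}
of radius~$3$. On $B'$ the structure is a fixed one, with several full turns in each
collar. There is one turn over $[0,\eta/2]$, and the remaining turns are evenly
distributed over $[\eta,1]$. The standard portions have total length
\[ m_e=\lfloor(w_e-2\eta)N\rfloor\ \text{ if }w_e>0,\qquad m_e=m_0\ \text{ if }w_e=0,\]
where $m_0$ is a constant large enough to allow this.

For $p$ near $\overline Z$, some value $\bn(z)$ with $z\in Z$ also bounds the lengths
at~$p$. Put
\[ v_e(p)=\max\bigl(\min(n_e(p),n_e(z)),\,m_e+c\bigr).\]
We can choose $z$ so that $\bv$ is a bound near~$\overline Z$. By (T2) and
Proposition~\ref{prop:sectors}, we may assume that each of finitely many given
sectors of the soft part of $T_e$ contains a Legendrian core of length at most
$v_e-m_e=O(\eta N)$. One sector will never be touched again. By (T3), its core
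continues along the axis to a core of $T_e$ of length at most~$v_e$.

If $\bv(p)\leq\bn(p)$ fails, then $\bv(p)\leq\bn(z)$, with a deficit of at least
$\eta N-c$ in some entry. In that case (i) will hold. So it remains to modify the
family such that all lengths are at most $v_e+b$, and such that near $\overline Z$
they have a bound of smaller energy than~$\bv$.

\smallskip
\emph{Step 2. The faces.}
For each face take $k+1$ close parallel copies, one for each colour. Thicken them
to disjoint open balls outside $B'$, the \emph{pillows}, which meet the adjacent
tubes and collars in thin sectors. The sectors not used for pillows are called
\emph{vacant}.

A \emph{leaf path} is a path in a leaf of $\LL$, or along a return band, made of
\emph{chords} in the faces and horizontal arcs on the cylinders of radius~$2$. Below
we specify finitely many disjoint leaf paths. Each is assigned a colour, and its
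chords are placed in the copies of the faces with that colour. If a chord is used
more than once, we take parallel copies of it.

Consider a parameter and a colour. In each pillow of this colour choose a convex
disc with Legendrian boundary. We take it flat and radial in the collars over
$[\eta,1-\eta]$, and we let its boundary pass through the soft parts along the cores
from Step~1, stabilised if necessary. All but $O(\eta N)$ ends of dividing arcs then
lie on the flat parts of the sides with $w_e>0$. There are two possibilities.

(A) \emph{On one of these flat parts, an interval of length $\eta$ contains both
ends of $d$ dividing arcs.} Realise a Legendrian arc in the disc that avoids these
arcs, and shrink the half-disc it cuts off into the tube. This can be done by an
isotopy in the pillow that disturbs the collars over $[\eta,1-\eta]$ only near the
given interval. It produces a core shorter by~$d$.

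(B) \emph{There is no such interval.} Then any arc with both ends on one such flat
part has them less than $\eta/2$ apart. Otherwise an innermost offending arc would
enclose, within an interval of length $\eta$, a number of arcs proportional to~$N$.
So there are only $O(d/\eta)$ arcs of this kind, and none if $d=1$. All but
$O(\eta N)$ arcs therefore join the flat parts of different sides. Counting ends,
we see that the number of arcs cutting off a corner is $2Nw_a+O(\eta N)$, where
$w_a$ is the width of the corresponding band. By an isotopy in the pillow, outside
the collars over $[\eta,1-\eta]$, we make the chords of the given colour Legendrian
and let them meet the dividing set minimally, that is, $O(\eta N)$ times. The
passages around the cylinders have bounded length. So each leaf path of this colour
is approximated by a Legendrian path of length $O(\eta N)$, provided the collars are
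undisturbed where it passes them.

Apply colouring with these isotopies. None of them affects the cores found in
Step~1. Each parameter near $\overline Z$ is now of type (A) or of type (B) for
some colour.

The remaining moves take place in finitely many disjoint \emph{regions}, which are
part of the configuration and contain the leaf paths. Each region has a
\emph{footprint}, a finite union of closed subintervals of $(0,1)$ in the edges,
over which we need the collars undisturbed. The footprints are pairwise disjoint.
For small $\eta$, an isotopy of type (A) affects at most one footprint, and at most
$k+1$ such isotopies are under way near any parameter. Thus among any $k+2$ regions
at least one is \emph{undisturbed}. We always provide $k+2$ regions for each purpose.
Outside the footprints, the collars will be used only in vacant sectors and along
their axes. In Cases 1 and~2 we take $d=1$.

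\smallskip
\emph{Case 1.}
If a triangle inequality fails, (B) is impossible for small~$\eta$, and we are
done. Otherwise take a thin return band on a strip of some edge~$e$. Its arcs can be
closed up to disjoint curves by vertical segments in a vacant sector of that strip.
These segments occupy at least a fixed fraction of the edge, and the curves bound
disjoint discs in the cell. As regions for each colour take neighbourhoods of some
of these discs, with the heights at which the arcs meet strips as footprints.
Enlarge $T_e$ by attaching all of them along the vertical segments. At a parameter
of type (B), an undisturbed disc lets us replace a segment of length proportional to
$N$ by an arc of length $O(\eta N)$. So some length drops near $\overline Z$, and none
rises.

\smallskip
\emph{Case 2.}
For each family $P$ of normal discs and each colour, take thin prisms
$D^2\times J$ in that family as regions. They are bounded laterally by the faces of
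that colour and the cylinders of radius~$2$. The leaf paths are the boundaries of
their top and bottom discs. Attach each prism to one adjacent tube along a vertical
segment in a vacant sector.

Consider a parameter of type (B). Since $d=1$, the dividing arcs that cut off a
given corner of a face are parallel and consecutive. So they all rise by the same
amount. A dividing curve starting halfway up an undisturbed prism runs once around
it, as it changes its height by $O(\eta N)$ only. Its holonomy $h_P$ depends only on
$P$ and is given by~\eqref{eqn:hol}. Multiply this formula by $w_P$ and sum over~$P$.
The rises cancel, since each arc in a face is traversed in opposite directions by
the discs on its two sides. There are $2\sum w_a$ corners in all, and the angles
around each edge add up to~$2\pi$. Hence
\[ \sum_P w_Ph_P=\sum_a w_a-\sum_e w_e,\quad\text{that is,}\quad
\sum_Pw_P(1-h_P)=\chi<0.\]
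So $h_P\neq1$ for some $P$, and by Lemma~\ref{lem:hol} one of the enlarged tubes has
a shorter core. Again no length rises.

\smallskip
\emph{Case 3.}
Here we shorten $K$ at a bounded cost to the other edges. The move is a form of the
light bulb trick, which works even when the base of the bigon contains the vertex.

Arrange that $\alpha$ is a leaf path and that $D$ crosses the other edges
transversely, away from their ends and from the heights at which $\alpha$ passes
them. The bigons $D\cup(\alpha\times[0,t])$ have nested regular neighbourhoods. We
let these contain the part of $T_K$ along the base, and also $B'$ and all soft parts
if the base passes through the vertex. For $t$ in a small interval $J$, their
boundaries sweep out a shell $S^2\times J$ in which the band and the tubes are
products. The shell is crossed twice by $T_K$, and some number $R$ of times by the
other tubes. As regions, for each pair of colours, take disjoint thinner shells.
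Each contains a sub-band $Q$, whose two ends are leaf paths of the first colour and
whose sides are vertical lines in vacant sectors along~$K$. The footprint consists
of the heights at which the shell crosses tubes or $Q$ passes them.

We apply colouring a second time, to the compact set of parameters of type~(B). In
an undisturbed region make $Q$ convex with Legendrian boundary. Its sides have
length proportional to $N$, and its ends have length $O(\eta N)$. If a dividing arc
has both ends on one side of $Q$, we attach a half-disc to $T_K$ and obtain a shorter
core.

Otherwise $Q$ contains many parallel arcs from side to side. Two copies of $Q$ and
the two cylinders of radius $2$ about $K$ form an annulus~$A$. Regard it as part of
the boundary of the ball lying \emph{outside} it in the shell. In
\eqref{eqn:hol} the rises cancel, and there are two corners with $\beta=2\pi$. So
$h=-1$, and Lemma~\ref{lem:hol} gives an arc shorter by~$2$. The isotopy to this arc
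takes place near a piece of $A$ of bounded length together with a disc $\Delta$ that
caps it off in the ball. It avoids $T_K$, but $\Delta$ crosses the other tubes $R$
times.

Make these tubes thin inside the region. Choose $\Delta$ convex, with Legendrian
boundary of length one, and meeting each tube in a meridian disc that has a single
dividing arc. By tightness, the dividing set of $\Delta$ is one arc running through
all these discs. Up to contactomorphism, there are thus only finitely many
possibilities for a neighbourhood of the piece of $A$, the disc $\Delta$ and the
crossing tubes. In each of these models choose, once and for all, a disc that
realises the isotopy, and an isotopy that pushes the crossing tubes off that disc.
By compactness the push raises their lengths, at all times, by at most a constant
depending only on~$R$. Perform the push, and then attach the disc to~$T_K$.

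At most $k+1$ of these moves are under way at any parameter. So $\ell_K$ does not
rise, and the other lengths rise by at most a constant $b_3$ that depends only on $R$
and~$k$. Near $\overline Z$, either $K$ gains at least $1$ or some edge gains $d$
by~(A), before this cost is deducted.

\smallskip
\emph{Case 4.}
Here we unwind an edge by rotating the vertex. Single out an ideal edge~$e_1$. Choose
a meridian of $K$ on $\partial B$ that passes through the terminal end of $T_{e_1}$ and
avoids all other tubes. Transported outwards through the leaves, it sweeps out an
annulus. Take a family of parallel copies $A_u$ lying beside $T_{e_1}$ and disjoint from
all tubes. We let each of them contain a flat strip in a vacant sector of the collar
of~$e_1$, and we slit it along the middle of this strip. The slit annuli fill a ball,
and the two edges of the slits sweep out flat \emph{walls}, a left and a right one.
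Attach this ball to $T_{e_1}$ along the left wall. As regions, for each pair of colours,
take disjoint subfamilies of the $A_u$, separated by \emph{buffers}. Each region is cut
off at its own height by a closed leaf path of the first colour, which determines its
footprint.

Let $\tau$ be a full twist, supported in a middle layer of $B'\setminus B$, about the
axis through the two ends of~$K$. We choose it to act as a Dehn twist on each~$A_u$. It
preserves $T_K$ and does not change $\ell_K$, for it alters the framing in opposite
senses at the two ends. A tight structure on $S^2\times I$ is determined up to isotopy
by its boundary~\cite{elia92}, \cite[Section~4.9]{geig08}. So there is a path
$\zeta_\rho$, $\rho\in[-1,1]$, of contact structures on this layer, fixed near its
boundary, with $\zeta_0$ the given structure and $\zeta_{\pm1}=\tau^{\pm1}_*\zeta_0$. By
compactness there is a constant $b_4$ such that passing through the layer with any
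$\zeta_\rho$ costs at most $b_4$ more than with~$\zeta_0$. We choose $b_4$ to serve for all
tubes, and also for a thin tube along the left wall in each buffer.

Apply colouring a second time to the parameters of type~(B). In an undisturbed region
we obtain a convex annulus $A$, bounded by a fixed Legendrian loop on $\partial B'$ and a
Legendrian loop of length $O(\eta N)$. The left edge $a$ of its slit has length
proportional to~$N$. Call $A$ \emph{slack} if $a$ is isotopic in $A$, relative to its ends,
to an arc with at least $2d$ fewer intersections with the dividing set. In that case
move this arc to the position of $a$, by an isotopy in a thin neighbourhood of $A$, and
make it Legendrian. This gives a gain of~$d$.

If $A$ is not slack, then all but $O(\eta N)$ of the intersections of $a$ with the dividing
set are essential crossings with spanning arcs, and these all wind in the same direction.
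So nearly all dividing arcs of the slit annulus run from the left to the right edge, and
either nearly all of them rise or nearly all of them fall. Accordingly we give $A$ a
\emph{sign}. Following one of these arcs in place of $a$ shortens $a$ by at least $1$ and
makes it wind once around~$K$. The twist $\tau^{\pm1}$, with the exponent determined by the
sign, cancels this winding. For the corresponding structure $\zeta_{\pm1}$ we can therefore
again move a shorter Legendrian arc to the position of $a$, by an isotopy in a thin
neighbourhood of $A$ and its continuation into~$B'$.

We claim that a gain of $d$ is available in the attached ball whenever $p$ lies in sets
$C_\alpha^+$ whose annuli have opposite signs. List all annuli with $p\in C_\alpha^+$ in the
order of~$u$. Each has parallel copies on both sides of the thin neighbourhood just used,
and between consecutive annuli the walls are intact. If one of these annuli has $d$ dividing
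arcs with both ends on its left edge, the claim is clear. Otherwise, in each of them, all but
$O(\eta N)$ arcs run from left to right, with rises $O(\eta N)$. Two consecutive annuli and
the two walls bound a ball. By~\eqref{eqn:hol}, a dividing curve around this ball has
holonomy $1$ exactly if its arcs in the two annuli have the same rise. Since both signs occur
in a list of at most $k+1$ annuli, for some consecutive pair the number of curves with
$h\neq1$ is proportional to~$N$. Either one of them has $|h|>d$, or $d$ of them have disjoint
segments on the left wall. Lemma~\ref{lem:hol} proves the claim.

Let $O$ be the open set of parameters in whose neighbourhood we have a gain of $d$ from (A),
from a slack annulus, or from the claim. The cores in the last two situations can be led
through $B'$ in an adjacent buffer. So on $O$ the gain persists for every $\rho$, up to the
cost~$b_4$. Outside $O$, the parameters covered by sets $C_\alpha$ with positive and with
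negative annuli form two disjoint compact sets. Choose a function $\rho(p)$ that equals the
appropriate value $\pm1$ near each of these sets, and put in $\zeta_{\rho(p)}$. Where
$\rho=\pm1$, perform the isotopies for the annuli with the corresponding sign, over
neighbourhoods of the sets $C_\alpha\setminus O$.

No length rises by more than~$b_4$. At a parameter near $\overline Z$, either some edge gains
$d$ before this cost is deducted, or $e_1$ becomes shorter by at least $1$ and $K$ becomes no
longer.

\smallskip
\emph{Step 3. The constants.}
In no case do the configuration and $\eta$ depend on $d$ or the~$W_e$. By compactness of the
simplex of weight vectors, finitely many $\bw$ suffice for the required cover. Let $b$ exceed
$b_4$ and the constants $b_3$ of these~$\bw$. Put $W_e=1$ for $e\neq K,e_1$. Then choose
successively
\[ W_{e_1}>b\sum_{e\neq K,e_1}W_e,\qquad W_K>b\sum_{e\neq K}W_e,\qquad d>b\sum_eW_e,\]
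the last for use in Cases 3 and~4, and finally $N_0$. Each of the alternatives above then
lowers the energy. All the estimates hold on finitely many compact sets of parameters, so they
define a bound~$\bn'$. This proves the lemma.
\end{proof}

\begin{rem}
In the proof of Theorem~\ref{thm:main}, hyperbolicity of $M$ entered only through the knot~$K$.
We needed that its exterior is hyperbolic and contains no essential punctured sphere or torus
with meridional boundary. The theorem thus holds for any closed, oriented, irreducible
$3$-manifold without projective planes that contains such a knot. We have not shown that all
irreducible atoroidal manifolds covered by~\cite{cgh09} are of this kind. Also, our bounds grow
with $k$, so the argument does not decide whether $\Tight(M)$ has the homotopy type of a finite
complex.
\end{rem}

\end{document}
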